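\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\smallskip\noindent\textit{#1}.}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Negative intermediate Ricci curvature on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Lohkamp provides every manifold of dimension $n\geq3$ with a complete metric of negative Ricci curvature. Ricci curvature is the last of the intermediate Ricci curvatures $\Ric_k$, $1\leq k\leq n-1$. The first is sectional curvature, whose negativity restricts the topology severely.

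We prove that every $n$-manifold has a complete metric with $\Ric_k<0$ as soon as $k\geq(2n+5)/3$. The metric is built one handle at a time, and it is closed off by a warped product of three hyperbolic manifolds over a disc.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Cartan--Hadamard theorem, a complete manifold of negative sectional curvature is aspherical. Gao and Yau~\cite{GY} discovered that no such statement holds for Ricci curvature in dimension three, and Lohkamp then dealt with all dimensions:

\begin{theorem*}[Lohkamp~\cite{Lo}]
Every manifold of dimension at least $3$ admits a complete metric of negative Ricci curvature.
\end{theorem*}

One would like to know at which point between Ricci and sectional curvature the topology begins to matter.

\subsection{Intermediate Ricci curvature}

The usual scale on which to pose this problem is the following.

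\begin{definition}
A Riemannian manifold has $\Ric_k<0$ if $\sum_{i=1}^k\sec(v\wedge e_i)<0$ for all orthonormal tangent vectors $v,e_1,\dots,e_k$.
\end{definition}

In dimension $n$, the case $k=1$ is negative sectional curvature and the case $k=n-1$ is negative Ricci curvature. The condition becomes stronger as $k$ decreases. Our main result says that, asymptotically, a full third of this scale is unobstructed.

\begin{theorem}\label{th:main}
Let $n$ and $k$ be integers with
\begin{equation}\label{eq:range}
\frac{2n+5}{3}\leq k\leq n-1.
\end{equation}
Then every smooth $n$-manifold without boundary, closed or open, admits a complete metric with $\Ric_k<0$.
\end{theorem}

Equivalently, for each $\ell\geq1$, all manifolds of dimension $n\geq3\ell+5$ carry complete metrics with $\Ric_{n-\ell}<0$. This applies in particular to spheres, exotic spheres and tori. Lohkamp's theorem is the case $\ell=1$, and we know of no published result covering all manifolds for any $\ell\geq2$. His theorem is not used in the proof.

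The closest recent work is that of Wang and Zhu~\cite{WZ} on extending boundary metrics. They show that positive Ricci curvature is flexible for that problem while $\Ric_{n-2}>0$ can be obstructed, and they attach $1$-handles to asymptotically hyperbolic manifolds of negative sectional curvature. On the positive side, Reiser and Wraith~\cite{RW} proved that Gromov's Betti number bound fails under $\Ric_k>0$ for $k\geq\lfloor n/2\rfloor+2$.

Theorem~\ref{th:main} does not locate the threshold. We do not claim that~\eqref{eq:range} is optimal, and we prove nothing for $2\leq k<(2n+5)/3$. In particular, we leave open whether spheres of all large dimensions admit $\Ric_k<0$ for one fixed $k$.

\subsection{Handles and summits}

The proof follows a handle decomposition. We keep the metric conformally compact, so that it expands exponentially towards the boundary to which the next handle is attached. A handle of index $j<n$ can be added once we have a suitable metric on its core $D^j$, and induction on the dimension supplies that metric. For $j=1$ this is a gluing at conformal infinity of the kind used in~\cite{MP,WZ}.

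The difficulty lies in the top handle, where the expansion has to stop. We replace this handle by a compact domain $X\subset\R^n$ of complicated topology, which we call a \emph{summit}. It carries metrics with $\Ric_k<0$ that expand inwards from an arbitrarily large boundary. Since $X$ fits in a chart of any $n$-manifold, and its complement needs no top handle, one summit in each dimension is enough.

Roughly, $X$ is a warped product $D^2\times Y_1\times Y_2\times Y_3$, where the $Y_i$ are hyperbolic manifolds of dimension about $n/3$, scaled down so that their curvature is very negative. A vector with a component along some $Y_i$ spans negatively curved planes with that factor. To handle vectors tangent to the disc, we perturb the three warping functions into general position, so that no direction in the interior is critical for all of them. Either way a vector sees about $n/3$ strongly negative directions, and this is where the fraction $2/3$ comes from.

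Two further points need attention. First, $X$ has to lie in $\R^n$. We arrange this by passing to a finite cover of $Y_1$ and puncturing it. Second, the boundary has to be large. We arrange this by attaching necks, each of which slows down the expansion of one factor while the other two compensate.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects the curvature formulas we use. Section~\ref{sec:handles} deals with handle attachment. Section~\ref{sec:embedding} is purely topological and provides the embedding into Euclidean space. Summits are constructed in Section~\ref{sec:summits}, and Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:app} gives consequences for manifolds with boundary and for minimal submanifolds.

\section{Preliminaries}\label{sec:prelim}

All manifolds and metrics are smooth. We treat curvature as the biquadratic form $R(v,w)=\sec(v\wedge w)\,|v\wedge w|^2$. Inequalities between such forms are meant to hold for all pairs $v,w$.

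\subsection{Flags}

A \textbf{flag} in an $n$-dimensional Euclidean space is a pair $(v,E)$, where $v$ is a unit vector and $E\subset v^\perp$ has dimension $k$. We write $R(v,E)=\sum_iR(v,e_i)$, where $(e_i)$ is an orthonormal basis of $E$. Thus $\Ric_k<0$ means that $R$ is negative on all flags. Equivalently, any $k$ eigenvalues of the quadratic form $R(v,\cdot)$ on $v^\perp$ have negative sum.

For orthogonal subspaces $V,V'$ with orthogonal projections $\pi,\pi'$, we set
\[
Q(v,w)=|v\wedge w|^2,\quad Q_V(v,w)=|\pi v\wedge\pi w|^2,\quad Q_{V,V'}(v,w)=|\pi v\otimes\pi'w-\pi w\otimes\pi'v|^2.
\]
An orthogonal decomposition into subspaces $V_i$ gives $Q=\sum_iQ_{V_i}+\sum_{i<j}Q_{V_i,V_j}$.

\begin{lemma}\label{lem:flags}
Let $(v,E)$ be a flag and let $V$ be a subspace.
\begin{enumerate}[label=(\roman*)]
\item If $2(\dim V-1)<k$ and $R\leq-cQ+2cQ_V$ with $c>0$, then $R(v,E)\leq-c$.
\item If $\dim V\geq n-k+1$ and $Q_V(v,E)=0$, then $v\perp V$.
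\item If $v\perp V$, then $\sum_i|\pi e_i|^2\geq k-(n-1-\dim V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $Q_V(v,\cdot)$ is nonnegative and has trace $(\dim V-1)|\pi v|^2$, while $Q(v,E)=k$. This gives (i). If $\pi v\neq0$ in (ii), then the $(k+1)$-dimensional space $\R v\oplus E$ lies in $V^\perp\oplus\R\pi v$, whose dimension is at most $k$. For (iii), note that $\sum_i|e_i-\pi e_i|^2\leq\dim(v^\perp\cap V^\perp)$.
\end{proof}

The following observation will be used several times.

\begin{lemma}\label{lem:compact}
Let $a,b$ be continuous functions on a compact space, with $b\geq0$ and with $a<0$ on $\{b=0\}$. Then $a-\kappa b<0$ for all large $\kappa$.
\end{lemma}

\begin{proof}
On the compact set $\{a\geq0\}$, the function $b$ has a positive lower bound.
\end{proof}

\subsection{Warped products}

Consider a metric $g_U+\sum_if_i^2g_i$ on $U\times\prod_iY_i$, where the $f_i$ are positive functions on $U$. Put $a_i=\nabla\log f_i$ and $P_i=f_i^{-1}\Hess f_i$. Decompose vectors as $v=v_U+\sum v_i$, set $\omega_i=v_U\otimes w_i-w_U\otimes v_i$, and abbreviate $Q_i=Q_{TY_i}$ and $Q_{ij}=Q_{TY_i,TY_j}$. The formulas of Bishop and O'Neill~\cite{BO}, applied one factor at a time, give
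\begin{equation}\label{eq:warped}
\begin{split}
R(v,w)={}&R_U(v_U,w_U)-\sum_i\bigl(P_i\otimes\langle\cdot,\cdot\rangle\bigr)(\omega_i,\omega_i)\\
&+\sum_i\Bigl(\frac{\sec_{g_i}(v_i\wedge w_i)}{f_i^2}-|a_i|^2\Bigr)Q_i-\sum_{i<j}\langle a_i,a_j\rangle Q_{ij}.
\end{split}
\end{equation}
All inner products are taken in the warped metric.

\subsection{Conformally compact metrics}

The induction requires us to keep track of an upper bound on sectional curvature as well.

\begin{definition}
Fix $k$. A metric is \textbf{admissible} if $\Ric_k<0$ and $\sec<1/k$. In dimensions at most $k$ the first condition is vacuous.
\end{definition}

Let $W$ be a compact manifold whose boundary components are divided into two possibly empty groups, $\partial W=\partial_-W\sqcup\partial_+W$. Let $\rho$ be a defining function for $\partial_+W$. A metric $g$ on $W\setminus\partial_+W$ is \textbf{conformally compact} if $\rho^2g$ extends to a smooth metric on $W$. Such metrics are negatively curved near $\partial_+W$~\cite{Ma}, and they are very flexible there:

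\begin{lemma}\label{lem:ends}
Let $g$ be admissible and conformally compact, and let $g_1$ be any conformally compact metric defined near $\partial_+W$. Then $g$ can be changed in an arbitrarily small neighborhood of $\partial_+W$ so that it remains admissible and agrees with $g_1$ near $\partial_+W$.
\end{lemma}

\begin{proof}
Write $g=\rho^{-2}\bar g_0$ and $g_1=\rho^{-2}\bar g_1$. Take $\theta:\R\to[0,1]$ smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\[\bar g=\bar g_0+\theta(-\ell^{-1}\log\rho)(\bar g_1-\bar g_0).\]
In fixed charts, $\rho\,\partial\bar g$ and $\rho^2\partial^2\bar g$ are $O(\rho+1/\ell)$. For $\bar g$-orthonormal $v,w$, the sectional curvature of $\rho^{-2}\bar g$ on their span is
\[
\rho^2\sec_{\bar g}(v\wedge w)+\rho\bigl(\Hess_{\bar g}\rho(v,v)+\Hess_{\bar g}\rho(w,w)\bigr)-|d\rho|_{\bar g}^2=-|d\rho|_{\bar g}^2+O(\rho+1/\ell).
\]
For large $\ell$ this is negative on $\{\rho\leq e^{-\ell}\}$. Elsewhere the metric is unchanged.
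\end{proof}

\section{Attaching handles}\label{sec:handles}

Throughout this section $k\geq2$ is fixed, and $g_S$ is the unit round metric on a sphere.

\subsection{Caps}

We first describe the metrics that we will put on the cores of handles.

\begin{definition}
A \textbf{$j$-cap of size $T$} is an admissible metric on $D^j$ that equals $d\tau^2+e^{2\tau}g_S$ on a collar $S^{j-1}\times[T,T+\varepsilon)$ of the boundary $\{\tau=T\}$. We say that \textbf{$j$-caps exist} if there is one of every sufficiently large size.
\end{definition}

Note that a cap expands as one moves inwards from its boundary.

\begin{lemma}\label{lem:lowcaps}
For $1\leq j\leq k$, $j$-caps exist.
\end{lemma}

\begin{proof}
Only the bound $\sec<1/k$ is required, so the case $j=1$ is trivial. For $j\geq2$ we use a metric $d\tau^2+\varphi^2g_S$. Its sectional curvatures are convex combinations of $-\varphi''/\varphi$ and $(1-\varphi'^2)/\varphi^2$.

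Fix a smooth function $b\geq-1/(2k)$ on $[0,\infty)$ that equals $1$ near $0$ and is eventually equal to $-1/(2k)$. The solution of $\varphi_1''=b\varphi_1$ with $\varphi_1(0)=\varphi_1'(0)=1$ has a first zero, where its slope is negative. Put $\varphi(\tau)=e^T\varphi_1(\tau-T)$. For large $T$, at every point up to this zero we have $\varphi\geq k$ or $\varphi'\leq-2$. Shortly before the zero we bend the graph upwards, keeping $\varphi''\geq-\varphi/(2k)$ and $\varphi'\leq-1$, until $\varphi'=-1$. We then continue linearly down to $0$. The metric closes up smoothly and has $\sec<1/k$.
\end{proof}

\subsection{The attachment}

We thicken a cap by warping it over hyperbolic space. The same construction appears in Ontaneda's work~\cite{On} under the name of hyperbolic extension.

\begin{lemma}\label{lem:extension}
Let $(P,g_P)$ be admissible and let $m\geq1$. Let $f$ be the hyperbolic cosine of the distance to a point of $\mathbb H^m$. Then $g_{\mathbb H^m}+f^2g_P$ is admissible.
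\end{lemma}

\begin{proof}
We have $\Hess f=fg_{\mathbb H^m}$ and $|df|^2=f^2-1$. Hence~\eqref{eq:warped} reads
\[R=-Q+f^{-2}(\sec_{g_P}+1)\,Q_{TP}.\]
Let $v$ be a unit vector, let $v_P$ be its component along $P$, and put $\theta=f^{-2}|v_P|^2\in[0,1]$. Each eigenvalue of $R(v,\cdot)$ on $v^\perp$ is either $-1$, or, when $v_P\neq0$, of the form $\theta\lambda-(1-\theta)$. Here $\lambda$ runs over the corresponding eigenvalues of $g_P$ in the direction of $v_P$.

All of these are less than $1/k$. A sum of $k$ of them that involves an eigenvalue $-1$ is therefore negative. Any other such sum is negative because $g_P$ has $\Ric_k<0$.
\end{proof}

\begin{proposition}\label{prop:handle}
Let $W$ be a compact $n$-manifold with an admissible, conformally compact metric $g$. Let $W'$ be obtained by attaching a handle of index $j\leq n-1$ to $\partial_+W$. If $j\geq1$, assume that $j$-caps exist. Then $W'$ has an admissible, conformally compact metric that agrees with $g$ on any given compact subset of $W\setminus\partial_+W$.
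\end{proposition}

\begin{proof}
For $j=0$ we add a copy of $\mathbb H^n$. Let $j\geq1$, and let $S^{j-1}\times\{x\in\R^{n-j}:|x|\leq1\}$ be the attaching region. By Lemma~\ref{lem:ends} we may assume that over this region, for small values of a collar coordinate $z$,
\[g=z^{-2}(dz^2+|dx|^2+g_S).\]
Write $(z,x)=e^{-\tau}\omega$, where $\omega$ lies in the closed unit hemisphere $H=\{\omega_0\geq0\}$ of dimension $n-j$. If $g_H$ denotes its round metric, then
\[g=\omega_0^{-2}\bigl(g_H+d\tau^2+e^{2\tau}g_S\bigr).\]

For large $T$ we remove the bundle of half-balls $\{|(z,x)|<e^{-T}\}$. Along $S^{j-1}\times H$ we glue in $D^j\times H$ with the metric $\omega_0^{-2}(g_H+g_P)$, where $g_P$ is a $j$-cap of size $T$. The result is $W'$, and the metric is smooth and conformally compact. Now $\omega_0^{-2}g_H$ is the hemisphere model of $\mathbb H^{n-j}$, in which $1/\omega_0$ is the hyperbolic cosine of the distance to the pole. So the new piece is admissible by Lemma~\ref{lem:extension}.
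\end{proof}

\section{Embedding punctured hyperbolic manifolds}\label{sec:embedding}

For a closed connected manifold $Y$, we write $Y^\circ$ for the complement of the interior of a smoothly embedded closed ball. The goal of this section is the following statement.

\begin{proposition}\label{prop:embedding}
For each $d\geq2$ there are closed, connected, stably parallelizable hyperbolic $d$-manifolds $Y$, of arbitrarily large injectivity radius, such that $Y^\circ\times D^2$ embeds in $\R^{d+2}$.
\end{proposition}

The method is Browder's~\cite{Br1}: we find a homotopy model for the complement and then realize it by surgery. The obstructions to this are torsion, and we remove them by passing to finite covers, in the spirit of~\cite{Su}.

A subgroup is a \textbf{virtual retract} if it is a retract of a subgroup of finite index. This property is inherited by its own subgroups of finite index. All right-angled Artin groups below are finitely generated. We use three known facts.
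\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} For each $d\geq2$ there is a closed hyperbolic $d$-manifold whose fundamental group is a virtual retract of a right-angled Artin group. Indeed, uniform arithmetic lattices of simplest type are virtually compact special~\cite{BHW,BW}, and such groups have a finite index subgroup of this kind~\cite{HW}.
\item\label{H2} A virtual retract $\Gamma$ of a right-angled Artin group is residually finite and good in the sense of Serre~\cite[Proposition~3.8]{MZ}. In particular, each class in $H^q(\Gamma;\Fp)$ with $q>0$ vanishes on some subgroup of finite index.
\item\label{H3} Every closed hyperbolic manifold has a stably parallelizable finite cover~\cite{Su}.
\end{enumerate}

\subsection{Braided covers}

\begin{definition}
A finite covering $\pi:Y'\to Y$ of finite complexes is \textbf{braided} if there is a continuous map $\phi:Y'\to\R^2$ that is injective on each fiber.
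\end{definition}

These are Hansen's polynomial coverings~\cite{Ha}. Pullbacks and components of braided covers are braided. So are compositions, as one sees from the map $\phi\circ\pi'+\varepsilon\phi'$ with $\varepsilon$ small. Every finite cover of a finite graph is braided, because the ordered configuration spaces of the plane are connected.

\begin{lemma}\label{lem:braided}
Let $Y$ be a connected finite complex whose fundamental group $\Gamma$ is a virtual retract of a right-angled Artin group $A$. Then every finite index subgroup of $\Gamma$ contains the group of a connected braided cover of $Y$.
\end{lemma}

\begin{proof}
We first take $Y$ to be the Salvetti complex of $A$, which is a finite classifying space, and we argue by induction on the number of generators. For the trivial group there is nothing to prove. Otherwise choose a generator $t$. Let $A^-$ be generated by the other generators, and let $C\subset A^-$ be generated by those that commute with $t$. Comparing presentations shows that $A=F\rtimes A^-$, where $F$ is the free group on the set $A^-/C$, permuted by $A^-$; see also~\cite{HS}.

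Let $N\subset A$ be normal of finite index. By induction, $N\cap A^-$ contains the group $A^-_1$ of a braided cover for $A^-$. Its preimage $A_1=F\rtimes A_1^-$ under the retraction $A\to A^-$ gives a braided cover of $Y$. The quotient of $A_1$ by the normal closure of $A_1^-$ is the free group on the finite set $A_1^-\backslash A^-/C$. The map $A_1\to A/N$ factors through this quotient. Hence the cover given by $A_1\cap N\subset A_1$ is pulled back from a finite cover of a finite graph, and it is braided. Composing the two covers completes the induction.

In general, let $\varrho$ retract a finite index subgroup of $A$ onto $\Gamma$, and let $\Gamma'\subset\Gamma$ have finite index. Then $\varrho^{-1}(\Gamma')$ contains the group $A'$ of a braided cover of the Salvetti complex. Pull this cover back along a map inducing the inclusion $\Gamma\subset A$. One component of the pullback has group $\Gamma\cap A'\subset\Gamma'$.
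\end{proof}

\subsection{A homotopy model for the complement}

Fix $d\geq4$. By \ref{H1}--\ref{H3} we can choose a closed, connected, stably framed hyperbolic $d$-manifold $Y_1$, of injectivity radius as large as we like, whose group is a virtual retract of a right-angled Artin group. By \ref{H2} and Lemma~\ref{lem:braided}, there is a tower of connected braided covers $\pi_i:Y_{i+1}\to Y_i$ such that $\pi_i^*$ vanishes on $H^q(Y_i;\Fp)$ for all $q>0$ and all primes $p\leq i$.

Take the maps $\phi_i:Y_{i+1}\to\R^2$ smooth and small. For small $\varepsilon_i>0$, the formula
\[(y,z)\mapsto(\pi_i(y),\phi_i(y)+\varepsilon_iz)\]
embeds $Y_{i+1}\times D^2$ in the interior of $Y_i\times D^2$. We regard all these manifolds as nested in $Y_1\times D^2$, from which they inherit stable framings. Choose a point $*\in\partial D^2$ and closed balls $\Delta_i\subset Y_i$, and set
\[
P=(Y_1\times D^2)/(Y_1\times\{*\}),\qquad K_i=P\setminus(Y_i\times\Int D^2),\qquad L_i=K_i\cup(\Delta_i\times D^2).
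\]
The space $P$ is contractible, and $L_i$ is the exterior of $Y_i^\circ\times D^2$ in it. We frame $Y_i\times S^1$ as the boundary of $Y_i\times D^2$, and $S^{d+1}$ as the boundary of a disc.

\begin{lemma}\label{lem:spherical}
The spaces $L_i$ are simply connected. They have no homology above degree $d+1$, and $H_{d+1}(L_i)\cong\Z$ is generated by $[Y_i\times S^1]$. For large $i$, the inclusion $Y_i\times S^1\to L_i$ is framed bordant to a map $s:S^{d+1}\to L_i$.
\end{lemma}

\begin{proof}
\step{Homology} The space $P$ is obtained from $L_i$ by attaching cells of dimension at least $3$, so $L_i$ is simply connected. With any coefficients, excision and duality give
\[\tilde H_q(K_i)\cong H_{q+1}(Y_i\times D^2,Y_i\times S^1)\cong H^{d+1-q}(Y_i).\]
Under these isomorphisms the inclusion $K_i\subset K_{i+1}$ induces $\pi_i^*$. Up to homotopy, $L_i$ is obtained from $K_i$ by attaching a $2$-cell along a meridian, which generates $H_1(K_i)\cong\Z$. Hence $H_q(L_i)=H_q(K_i)$ for $q\geq2$. This proves the claims about homology.

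\step{The limit space} Since $L_{i+1}$ is simply connected, the inclusion $K_i\subset K_{i+1}$ extends to a map $L_i\to L_{i+1}$. Let $L_\infty$ be the mapping telescope. By our choice of tower, $\tilde H_q(L_\infty;\Fp)=0$ for all $p$ and all $q\neq d+1$.

The group $H_d(L_i)\cong H^1(Y_i)$ is free, so $H^{d+1}(L_i)\cong\Z$. By Hopf's theorem, maps $L_i\to S^{d+1}$ are classified by their degree. The maps of degree one therefore assemble to a map $c:L_\infty\to S^{d+1}$, which is an isomorphism on mod $p$ homology for every $p$. Its homotopy fiber $\Theta$ is simply connected and, by the Serre spectral sequence, has trivial reduced mod $p$ homology for every $p$. So the reduced homology groups of $\Theta$ are rational vector spaces, and hence so are its homotopy groups.

\step{The map $s$} The space $L_1$ is homotopy equivalent to the suspension of $Y_1$, so it is rationally a wedge of spheres. Thus a nonzero multiple of the generator of $H_{d+1}(L_1)$ is spherical. It follows that the image of the boundary map $\pi_{d+1}(S^{d+1})\to\pi_d(\Theta)$ is torsion, and therefore zero. So $c$ has a homotopy section $s$. By compactness, $s$ factors through $L_i$ for large $i$.

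\step{The bordism} Stably, $L_\infty$ splits as the wedge of $S^{d+1}$ and the cofiber of $s$. This cofiber has uniquely divisible reduced homology, and hence uniquely divisible stable homotopy. Consequently the reduced stable homotopy group $\pi^s_{d+1}(L_\infty)$ is torsion free. The stable Hurewicz map has torsion kernel, so it is injective on this group.

By the Pontryagin--Thom construction, this group is reduced framed bordism. The inclusion of $Y_i\times S^1$ defines a class $\alpha_i\in\pi^s_{d+1}(L_i)$. The region between $Y_i\times S^1$ and $Y_{i+1}\times S^1$ lies in $K_{i+1}$ and shows that $\alpha_i$ maps to $\alpha_{i+1}$. The limit class has the same Hurewicz image as $[s]$, so the two are equal. They are then already equal in $L_i$ for large $i$.
\end{proof}

\subsection{Surgery}

We recall what we need from~\cite[Sections I.3 and II.1]{Br2}. Poincar\'e duality is meant with integer coefficients.
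\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Suppose a Poincar\'e complex is the union of two subcomplexes. If one of them, relative to the intersection, is a Poincar\'e pair for the restricted fundamental class, then so is the other.
\item\label{S2} Consider a normal map of degree one from a compact manifold of dimension at least $6$ to a Poincar\'e pair $(L,\partial L)$, with $L$ simply connected. Suppose it is a homology isomorphism on the boundary. If its surgery obstruction vanishes, it is normally bordant, relative to the boundary, to a homotopy equivalence onto $L$.
\item\label{S3} The obstruction is additive under boundary connected sum. Each of its values is realized by a normal map from a plumbing to a disc that is a homotopy equivalence on the boundary.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:embedding}]
For $d=2,3$, every closed orientable $d$-manifold is stably parallelizable and embeds in $\R^{d+2}$; for $d=3$ the embedding is due to Hirsch~\cite{Hi}. The normal bundle is an oriented plane bundle with zero Euler class, so it is trivial. Residual finiteness provides large injectivity radius.

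Let $d\geq4$. Take $i\geq2$ as in Lemma~\ref{lem:spherical} and drop it from the notation. Put $V=Y^\circ\times D^2$ with rounded corners, so that $P=V\cup_{\partial V}L$. The piece $\Delta\times D^2\subset L$ provides a framed bordism in $L$ between $\partial V$ and $Y\times S^1$. Hence there is a framed bordism $W\to L$ from the inclusion of $\partial V$ to $s$.

Using a mapping cylinder, regard $\partial L=\partial V\sqcup S^{d+1}$ as a subcomplex of $L$. The union of $L$ and $V\sqcup D^{d+2}$ along $\partial L$ is $P\cup_sD^{d+2}\simeq S^{d+2}$. Its fundamental class clearly restricts to that of $D^{d+2}$. It also restricts to that of $V$, because $L\cup_sD^{d+2}$ has no homology in degrees $d+1$ and $d+2$. By \ref{S1}, $(L,\partial L)$ is a Poincar\'e pair. The boundary map $H_{d+2}(L,\partial L)\to H_{d+1}(\partial L)$ is injective, with image generated by $[\partial V]-[S^{d+1}]$. So $W\to L$ has degree one, and the framing makes it a normal map.

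By \ref{S3} we can cancel its surgery obstruction by adding a plumbing along the boundary component $S^{d+1}$. This replaces that component by a homotopy sphere. By \ref{S2} we may then assume that $W\to L$ is a homotopy equivalence. The manifold $V\cup_{\partial V}W$ is now homotopy equivalent to $P$. It is thus contractible, it has simply connected boundary, and its dimension is $d+2\geq6$. By the h-cobordism theorem~\cite{Mi} it is a disc. This embeds $V$, and hence a slightly smaller copy of $Y^\circ\times D^2$, in $\R^{d+2}$.
\end{proof}

\section{Summits}\label{sec:summits}

In this section $n$ and $k$ satisfy~\eqref{eq:range}.

\begin{definition}
A \textbf{summit} is a nonempty compact domain $X\subset\R^n$ with smooth boundary, together with a constant $a>0$ and a metric $h$ on $\partial X$, that has the following property. For arbitrarily large $T$, there is an admissible metric on $X$ that equals $a^2dt^2+e^{2t}h$ on a collar $\partial X\times[T,T+\varepsilon)$ of the boundary $\{t=T\}$.
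\end{definition}

\begin{theorem}\label{th:summit}
There exists a summit.
\end{theorem}

We construct the domain and a first metric on it in Section~\ref{ssec:core}. We enlarge its boundary in Section~\ref{ssec:necks}.

Write $n-2=d_1+d_2+d_3$ with $d_1\leq d_2\leq d_3\leq d_1+1$. From~\eqref{eq:range} we get
\begin{equation}\label{eq:dims}
d_i\geq n-k+1\geq2\qquad\text{and}\qquad2(d_1+1)<k.
\end{equation}

\subsection{Three functions on a disc}

Let $B\subset\R^2$ be the closed unit disc. We call its coordinates $x_2,x_3$, to match the factors they will be used for. Put $\psi=1-x_2^2-x_3^2$. Choose a metric $g_B$ that equals $d\psi^2+e^{2\psi}d\vartheta^2$ on the collar $\{\psi\leq1/2\}$, where $\vartheta$ is the polar angle. On this collar the Gauss curvature is $K_B=-1$, and $\Hess\psi=e^{2\psi}d\vartheta^2$.

Take $\chi:\R\to[0,1]$ smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Set
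\[u_1=\psi,\qquad u_i=\psi+\varepsilon\chi(\psi)x_i\quad(i=2,3).\]

\begin{lemma}\label{lem:disc}
There are $\varepsilon>0$ with $\varepsilon|\chi'|\leq1$, and $\Lambda>8$, such that
\[\sum_{i=1}^3\mu_i\bigl(\Lambda^2du_i(e)^2+\Lambda\Hess u_i(e,e)\bigr)>\max|K_B|\]
for all unit vectors $e\in TB$ and all $\mu_1,\mu_2,\mu_3\in[1,n]$.
\end{lemma}

\begin{proof}
Suppose that all $du_i(e)$ vanish. Then $e$ is based in the collar, since otherwise $dx_2(e)=dx_3(e)=0$. As $d\psi(e)=0$, we get $\Hess u_i(e,e)=1+O(\varepsilon)$, which is positive if $\varepsilon$ is small. By Lemma~\ref{lem:compact}, there are $\Lambda_0,c>0$ with
\[\sum_i\mu_i\bigl(\Lambda_0du_i(e)^2+\Hess u_i(e,e)\bigr)\geq c\]
for all $e$ and $\mu_i$. For $\Lambda\geq\Lambda_0$, the sum in the statement is at least $c\Lambda$.
\end{proof}

We fix $\varepsilon$ and $\Lambda$, and we put $f_1=e^{\Lambda\psi}$.

\subsection{Making room for the puncture}

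Proposition~\ref{prop:embedding} concerns punctured manifolds, so the disc has to shrink and disappear as we approach the puncture. We describe this on $U=B\times\R$. The second coordinate $r$ will be the distance to the puncture, up to an additive constant.

Choose smooth functions $\beta$ and $\lambda>0$ of $r$ as follows, where $K$ is a large constant.
\begin{itemize}
\item $\beta=0$ on $[0,\infty)$, $0<\beta\leq1/8$ on $(-\infty,0)$, $\beta=1/8$ on $(-\infty,-1]$, and $|\beta'|\leq1$.
\item $\lambda=1$ on $[0,\infty)$, $\lambda'>0$ on $(-\infty,0)$, $\lambda(-1)\geq1/2$, and $\lambda'/\lambda=K$ on $(-\infty,-1]$.
\end{itemize}
Define
\[g_U=\lambda^2g_B+f_1^2dr^2,\qquad G(r)=\int_0^r\frac{\beta}{\lambda^2},\qquad\Phi=\psi+G.\]
Then $G=0$ for $r\geq0$, $G\geq-1/2$ for $r\geq-1$, and $G\to-\infty$ as $r\to-\infty$.

\begin{lemma}\label{lem:convex}
If $K$ is large, there are $0<\eta<1/8$ and $K_0>0$ such that $d\Phi\neq0$ and $K_0\,d\Phi^2+\Hess\Phi>0$ on $\{0\leq\Phi\leq\eta\}$.
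\end{lemma}

\begin{proof}
Let $v=e+\tau\partial_r$ with $e\in TB$. Measuring $e$ and $d\psi$ with $g_B$, we compute
\begin{align}
\Hess r(v,v)&=\lambda\lambda'f_1^{-2}|e|^2-2\Lambda\,d\psi(e)\,\tau,\label{eq:hessr}\\
\Hess\psi(v,v)&=\Hess_B\psi(e,e)-2\frac{\lambda'}{\lambda}d\psi(e)\,\tau+\frac{\Lambda f_1^2}{\lambda^2}|d\psi|^2\tau^2.\notag
\end{align}
If $d\Phi(v)=0$, then $d\psi(e)=-G'\tau$. Since $G''+2G'\lambda'/\lambda=\beta'/\lambda^2$, we obtain
\[
\Hess\Phi(v,v)=\Hess_B\psi(e,e)+2\Lambda\,d\psi(e)^2+\frac{\beta\lambda'}{\lambda f_1^2}|e|^2+\frac{\beta'+\Lambda f_1^2|d\psi|^2}{\lambda^2}\tau^2.
\]

Consider a point of $\{\Phi=0\}$ and a nonzero $v\in\ker d\Phi$. If $r\geq-1$, then $\psi\leq1/2$. In that case the first two terms together are positive definite in $e$, the third is nonnegative, and the last is at least $(\Lambda-1)\tau^2$. If $r\leq-1$, then $\beta'=0$, and $e\neq0$ because $G'>0$. The third term is then $Kf_1^{-2}|e|^2/8$, which dominates the first for large $K$.

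So along $\{\Phi=0\}$ we have $d\Phi\neq0$, and $\Hess\Phi$ is positive definite on $\ker d\Phi$. The set $\{\Phi\geq0,\ r\leq0\}$ is compact, and nothing depends on $r$ for $r\geq0$. The claim follows from Lemma~\ref{lem:compact} and continuity.
\end{proof}

We fix $K,\eta,K_0$, and we fix $r_0>0$ with $G(-r_0)<-1$. Next we choose a smooth, strictly increasing, convex function $F$ on $[0,\infty)$ with
\[F(\eta/2)=0,\qquad F''\geq K_0F'\ \text{ on }[0,\eta],\qquad F(s)=e^{\Lambda s}\ \text{ for }s\geq1/4.\]
To obtain it, take a small positive multiple of $e^{K_0s}-e^{K_0\eta/2}$ on $[0,\eta]$. Since $\Lambda>8$ and $\eta<1/8$, the slope of the chord over $[\eta,1/4]$ then lies strictly between the slopes at its ends, so we can interpolate convexly.

On $\{\Phi\geq\eta\}$ we define
\begin{equation}\label{eq:fi}
f_i=F(\Phi)\,e^{\varepsilon\Lambda\chi(\Phi)x_i}\qquad(i=2,3).
\end{equation}
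These functions satisfy $\partial_rf_i\geq0$, because $G'\geq0$, $\varepsilon|\chi'|\leq1$, and $F'/F=\Lambda$ wherever $\chi'\neq0$.

\subsection{The core}\label{ssec:core}

\begin{proposition}\label{prop:core}
There are closed Riemannian manifolds $(Y_j,g_j)$, $j\in\{0,2,3\}$, and a compact domain $X\subset\R^n$ with $\partial X=Y_0\times Y_2\times Y_3$, such that:
\begin{itemize}
\item $2\dim Y_j<k$ for each $j$, and $g_2,g_3$ are hyperbolic;
\item for every large $N$, there is a metric on $X$ with $\Ric_k<0$ that equals
\[ds^2+e^{2s}g_0+\delta^2e^{2Ns}(g_2+g_3)\]
near $\partial X$, where $s$ is the distance to $\partial X$ and $\delta>0$ depends on $N$.
\end{itemize}
\end{proposition}

\begin{proof}
\step{The domain} Let $\kappa\geq1$ be a constant. It will be chosen below using only the data on $U$. Take hyperbolic manifolds $(Y_i,g_i)$ of dimensions $d_i$, $i=1,2,3$, from Proposition~\ref{prop:embedding}, with $Y_1$ of injectivity radius greater than $\kappa(r_0+1)$. Pick $y_0\in Y_1$, and let $r+r_0$ be the distance to $y_0$ in the metric $\kappa^{-2}g_1$.

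Our functions on $U$ do not depend on $r$ for $r\geq0$, so they define smooth functions on $B\times(Y_1\setminus\{y_0\})$. The set
\[\Omega=\{\Phi\geq0\}\subset B\times Y_1\]
is a compact manifold with smooth boundary $Y_0=\{\Phi=0\}$ of dimension $d_1+1$. It avoids $B\times\{y_0\}$, so it embeds in $\R^{d_1+2}$.

For $i=2,3$, the normal bundle of $Y_i\subset\R^{2d_i+1}$ is stably trivial and of rank $d_i+1$, hence trivial. So $\R^m\times Y_i$ embeds in $\R^{m+d_i}$ for all $m\geq d_1+2$. It follows that $X=\Omega\times Y_2\times Y_3$ embeds in $\R^n$. The first item holds by~\eqref{eq:dims}.

We consider metrics on $X$ of the form
\begin{equation}\label{eq:metric}
g_\Omega+\kappa^{-2}(f_2^2g_2+f_3^2g_3),\qquad g_\Omega=\lambda^2g_B+\kappa^{-2}f_1^2g_1,
\end{equation}
at first in two cases:
\begin{enumerate}[label=(\Alph*)]
\item on $\{\Phi\geq\eta\}$, with $f_2,f_3$ given by~\eqref{eq:fi};
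\item on $\{0\leq\Phi\leq\eta\}$, with $f_2=f_3=F(\eta)$ constant.
\end{enumerate}
Case (B) will only be used for comparison.

\step{The curvature} At a point with $r>0$ the curvature tensor is the same as at a point with $r=0$ over the same point of $B$. So we may assume $r\leq0$. In polar coordinates about $y_0$, the metric~\eqref{eq:metric} is a warped product over $(U,g_U)$ with fibers $S=S^{d_1-1}$, $Y_2$ and $Y_3$. The warping function of $S$ is $f_S=f_1\kappa^{-1}\sinh(\kappa(r+r_0))$.

Put $\zeta=\kappa\coth(\kappa(r+r_0))\geq\kappa$. Using~\eqref{eq:hessr}, we find
\begin{gather*}
a_S=\nabla\log f_1+\zeta\nabla r,\qquad f_S^{-2}-|a_S|^2=-\kappa^2f_1^{-2}-|\nabla\log f_1|^2,\\
P_S=f_1^{-1}\Hess f_1+\kappa^2dr^2+\zeta\lambda\lambda'f_1^{-2}g_B.
\end{gather*}
In the last formula the two terms containing $\zeta\,d\psi\,dr$ have cancelled. Substituting into~\eqref{eq:warped}, with $TY_1=\R\partial_r\oplus TS$, gives
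\[
R=R_0-\kappa^2\sum_{i=1}^3\frac{Q_i}{f_i^2}-\frac{\zeta}{f_1^2}\Bigl(\frac{\lambda'}{\lambda}Q_{TB,TS}+\sum_{i=2}^3(\partial_r\log f_i)\,Q_{TS,TY_i}\Bigr).
\]
Here $R_0$ is the curvature of the warped product over $U$ with warping functions $f_1,f_2,f_3$ and flat fibers of dimensions $d_1-1,d_2,d_3$. In adapted orthonormal frames, it depends neither on $\kappa$ nor on the $Y_i$. Since $\partial_rf_i\geq0$, we conclude that
\begin{equation}\label{eq:RD}
R\leq R_0-\kappa D,\qquad D=\sum_{i=1}^3\frac{Q_i}{f_i^2}+\frac{\lambda'}{\lambda f_1^2}Q_{TB,TS}\geq0.
\end{equation}

\step{Choosing $\kappa$} Let $(v,E)$ be a flag with $D(v,E)=0$. By~\eqref{eq:dims} and Lemma~\ref{lem:flags}(ii), $v$ is tangent to $B$. By Lemma~\ref{lem:flags}(iii),
\[Q_{TB,TS}(v,E)\geq k-n+d_1\geq1.\]
Hence $\lambda'=0$, that is, $r=0$. At $r=0$, the form $R_0$ is the curvature of a warped product over $(B,g_B)$ with flat fibers of dimensions $d_1,d_2,d_3$. Therefore
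\[R_0(v,E)=\mu_0K_B-\sum_{i=1}^3\mu_i\,\frac{\Hess_Bf_i(v,v)}{f_i}.\]
Here $\mu_0\in[0,1]$, and $\mu_i$ is the trace over $E$ of the projection to $TY_i$. By Lemma~\ref{lem:flags}(iii) we have $2\leq\mu_i\leq n$.

If $\psi\geq1/4$, then $f_i=e^{\Lambda u_i}$, and $R_0(v,E)<0$ by Lemma~\ref{lem:disc}. If $\psi\leq1/4$, then $K_B=-1$ and $\Hess_Bf_1>0$, while $f_2=f_3$ is convex in both (A) and (B). So again $R_0(v,E)<0$.

We now apply Lemma~\ref{lem:compact} to~\eqref{eq:RD}, on the spaces of flags over the two compact parts of $\{\Phi\geq0,\ r\leq0\}\subset U$. It yields a $\kappa$, independent of the $Y_i$, for which $\Ric_k<0$ in both (A) and (B). We fix this $\kappa$, and then the $Y_i$.

\step{The collar} It remains to extend the metric (A) over $\{0\leq\Phi\leq\eta\}$. On this set, the Hessian of $\Phi$ for $g_\Omega$ is the direct sum of its Hessian on $U$ and of a multiple of the metric on $TS$. The multiple is
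\[\langle a_S,\nabla\Phi\rangle=\Lambda|\nabla\psi|^2+\zeta G'f_1^{-2},\]
which is positive since $d\Phi\neq0$. So the conclusion of Lemma~\ref{lem:convex} holds for $g_\Omega$ too.

The gradient lines of $\Phi$ identify the collar in $\Omega$ with $Y_0\times[0,\eta]$, in such a way that $g_\Omega=w^2ds^2+h_s$ with $s=\Phi$ and $w$ a positive function. Positivity of $\Hess\Phi$ on $\ker d\Phi$ is equivalent to $\partial_sh_s>0$. Put $g_0=h_0/2$, and let $\theta(s)$ be nondecreasing, equal to $0$ near $0$ and to $1$ for $s\geq\eta/4$. We replace $w$ and $h_s$ by
\[(1-\theta)+\theta w\qquad\text{and}\qquad(1-\theta)e^{2s}g_0+\theta h_s.\]
Since $e^{2s}g_0<h_s$, the new family of metrics still has positive derivative. The new $g_\Omega$ equals $ds^2+e^{2s}g_0$ near $Y_0$, and it is unchanged for $s\geq\eta/4$.

Given $N\geq K_0$, choose $c_0>0$ with $c_0e^{N\eta}<F(\eta)$. On the collar we let $f_2=f_3=f$ be a regularized maximum of $F(s)$ and $c_0e^{Ns}$. By this we mean that we apply a smooth convex function of two variables that is nondecreasing in each and agrees with the maximum outside a thin neighborhood of the diagonal. Then $0<f\leq F(\eta)$, and $f=F$ near $s=\eta$. Moreover $f=c_0e^{Ns}$ for $s\leq\eta/4$, where $F$ is negative. So~\eqref{eq:metric} is a smooth metric on $X$, and it has the required form near $\partial X$.

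\step{Curvature on the collar} On $\{\eta/4\leq s\leq\eta\}$, both $F(s)$ and $e^{Ns}$ are convex functions on $\Omega$, and hence so is $f$. Applying~\eqref{eq:warped} with base $\Omega$ gives
\[R\leq R_\Omega-\kappa^2F(\eta)^{-2}(Q_2+Q_3).\]
The right-hand side is the curvature in case (B), which is negative on flags.

On $\{s\leq\eta/4\}$ we have $f^{-1}\Hess f=N(N\,ds^2+\Hess s)$ and $|\nabla\log f|^2=N^2|ds|^2$. The form $\Hess s$ is positive definite on $\ker ds$. So there is $c_1>0$ such that both quantities are bounded below by $c_1N$ for all large $N$. If $C$ is an upper bound for the sectional curvature of $g_\Omega$, then
\[R\leq C\,Q_{T\Omega}-c_1N\,(Q-Q_{T\Omega}).\]
Since $2(\dim\Omega-1)=2(d_1+1)<k$, Lemma~\ref{lem:flags}(i) gives $\Ric_k<0$ as soon as $c_1N\geq C$.
\end{proof}

\subsection{Necks}\label{ssec:necks}

We keep the manifolds $Y_0,Y_2,Y_3$ of Proposition~\ref{prop:core}, and we let $C>0$ be an upper bound for the sectional curvature of $g_0$. A \textbf{neck} is a metric
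\[e^{2\nu(y)}dy^2+\sum_{j\in\{0,2,3\}}\varphi_j(y)^2g_j\]
on the product of $\partial X$ with an interval, such that $(\log\varphi_j)'=1$ for two of the indices. For the remaining index $i$ we write $p=(\log\varphi_i)'$, and we call $Y_i$ the \textbf{slow factor}. The coordinate $y$ will always increase towards the core.

\begin{lemma}\label{lem:neck}
Suppose that a neck satisfies
\[0<p\leq1,\qquad\nu'\leq1-p,\qquad p'+p^2-p\nu'\geq-p,\qquad p\,\varphi_0^2e^{-2\nu}>kC.\]
Then $\Ric_k<0$ and $\sec\leq2e^{-2\nu}$.
\end{lemma}

\begin{proof}
Ignore for a moment the intrinsic curvature of the factors. By~\eqref{eq:warped}, the curvature operator is then diagonal. If $j,j'$ denote possibly equal indices different from $i$, its eigenvalues are $e^{-2\nu}$ times the following:
\[
\begin{array}{c|c|c|c|c}
\partial_y\wedge TY_i&TY_i\wedge TY_i&\partial_y\wedge TY_j&TY_i\wedge TY_j&TY_j\wedge TY_{j'}\\\hline
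-(p'+p^2-p\nu')&-p^2&-(1-\nu')&-p&-1
\end{array}
\]
The first two entries are at most $p$, and the last three are at most $-p$. Put $c=pe^{-2\nu}$ and $V=\R\partial_y\oplus TY_i$. Restoring the intrinsic curvature, we get
\[R\leq-cQ+2cQ_V+C\varphi_0^{-2}Q,\qquad\text{where }C\varphi_0^{-2}<c/k.\]
Thus $\sec\leq2c$. Since $2\dim Y_i<k$, Lemma~\ref{lem:flags}(i) shows that $R$ is negative on flags.
\end{proof}

For a triple $A=(A_0,A_2,A_3)$ of positive numbers, we write $g_A$ for the germ at $y=0$ of $dy^2+e^{2y}\sum_jA_j^2g_j$. The key point is that $A$ can decrease as we move towards the core, provided that the overall scale grows.

\begin{lemma}\label{lem:cycle}
There are constants $\gamma>0$, $b>1$ and $A_*>0$ with the following property. Whenever $A_0\geq A_*$, there is a metric on the product of $\partial X$ with a compact interval that has $\Ric_k<0$ and $\sec\leq2$, begins with the germ $g_{e^\gamma A}$, and ends with the germ $b^2g_A$.
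\end{lemma}

\begin{proof}
Choose $L$ and a smooth function $p:[0,L]\to[1/5,1]$, equal to $1$ near both ends, such that
\[p'\geq-2p^2\qquad\text{and}\qquad\sigma:=\int_0^Lp<L/4.\]
For instance, let $p$ descend slowly to $1/5$, stay there for a long time, and return to $1$. Put $\nu(y)=\int_0^y(1-p)\geq0$. The first three conditions of Lemma~\ref{lem:neck} then hold.

Consider the neck with these data and slow factor $Y_i$, beginning with a germ $g_{A'}$. At $y=L$ we have $e^\nu=e^{L-\sigma}$, $\varphi_i=e^\sigma A'_i$, and $\varphi_j=e^LA'_j$ for $j\neq i$. So, after translating $y$, it ends with the germ $e^{2(L-\sigma)}g_{A''}$, where
\[A''_i=e^{2\sigma-L}A'_i,\qquad A''_j=e^\sigma A'_j\quad(j\neq i).\]

We concatenate three such necks, rescaled to match, so that each factor is slow exactly once. The net effect is to multiply every entry of the triple by $e^{4\sigma-L}$. We therefore set $\gamma=L-4\sigma$ and $b=e^{3(L-\sigma)}$.

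The quantity $\varphi_0e^{-\nu}$ is invariant under rescaling. It can decrease only along the neck in which $Y_0$ is slow, and there its logarithmic derivative is $2p-1\geq-1$. So it stays above $e^{-L}A_0$. The last condition of Lemma~\ref{lem:neck} therefore holds if $A_*^2>5kCe^{2L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:summit}]
Take the metric of Proposition~\ref{prop:core} and multiply it by $N^2$. With $y=Ns$, it reads
\[dy^2+N^2e^{2y/N}g_0+N^2\delta^2e^{2y}(g_2+g_3)\]
near the boundary. This is a neck with $\nu=0$, slow factor $Y_0$, and $p=1/N$.

We first extend it outwards by a neck of length $\ell=\log N+1$, again with $\nu=0$ and slow factor $Y_0$. Parametrize this neck by $[0,\ell]$ and take $p=e^{-\theta}$, where $0\leq\theta'\leq1$, $\theta=0$ near $0$, and $\theta=\log N$ near $\ell$. Then $p'\geq-p$. Also $\theta(y)\geq y-1$, so that $\int p<3$. It follows that $\varphi_0\geq Ne^{-3}$ and $p\varphi_0^2\geq Ne^{-6}$ along this neck. For large $N$, Lemma~\ref{lem:neck} applies, and the new boundary germ is $g_A$ with $A_0\geq A_*$. We fix such an $N$ and call the resulting metric $g_*$.

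Given $J\geq1$, we concatenate $J$ of the metrics of Lemma~\ref{lem:cycle}, multiplied successively by $1,b^2,b^4,\dots$. This leads from the germ $g_{e^{J\gamma}A}$ to the germ $b^{2J}g_A$, where we attach $b^{2J}g_*$. We have only added collars, so the result is a metric on $X$. It has $\Ric_k<0$, and for large $J$ it has $\sec\leq2$ everywhere. Near the boundary, with $t=y+J\gamma$, it reads $dt^2+e^{2t}\sum_jA_j^2g_j$.

After multiplication by $3k$ the metric is admissible. So $X$ is a summit, with $a^2=3k$, $h=3k\sum_jA_j^2g_j$ and $T=J\gamma$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $n$ and $k$ satisfying~\eqref{eq:range}. Every $j$ with $k<j\leq n$ satisfies~\eqref{eq:range} with the same $k$. So Theorem~\ref{th:summit} provides a summit in each of these dimensions.

\begin{proposition}\label{prop:caps}
For all $1\leq j\leq n$, $j$-caps exist.
\end{proposition}

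\begin{proof}
We argue by induction on $j$. By Lemma~\ref{lem:lowcaps} we may assume $j>k$. Place a summit $(X,a,h)$ in the interior of $D^j$. Put $W=D^j\setminus\Int X$, with $\partial_-W=\partial D^j$ and $\partial_+W=\partial X$. Every component of $W$ meets $\partial_+W$. Hence $W$ is obtained from a collar of $\partial_-W$ by attaching handles of index at most $j-1$.

Given $T>0$, we give this collar the metric $d\tau^2+e^{2\tau}g_S$, $\tau\in[T,\infty)$. It is conformally compact, with $\rho=e^{-\tau}$, and it has negative sectional curvature. By the induction hypothesis and Proposition~\ref{prop:handle}, we obtain an admissible, conformally compact metric on $W$ that is unchanged near $\partial_-W$.

By Lemma~\ref{lem:ends} we may assume that it equals $a^2dt^2+e^{2t}h$ near $\partial_+W$, where $t=-\log\rho$. We cut it off at one of the large values of $t$ provided by the summit, and we glue in the corresponding metric on $X$. The result is a $j$-cap of size $T$.
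\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that the manifold $M$ is connected. By Proposition~\ref{prop:caps}, Proposition~\ref{prop:handle} applies to all handles of index at most $n-1$.

\step{The closed case} Place a summit $X$ in a chart of $M$. The manifold $W=M\setminus\Int X$ has no closed component, so it is built from the empty set by handles of index at most $n-1$. It therefore has an admissible, conformally compact metric with $\partial_+W=\partial X$. We glue in $X$ as in the previous proof.

\step{The open case} An open manifold has a proper Morse function that is bounded below and has no local maxima. So $M$ is exhausted by compact domains $M_i\subset\Int M_{i+1}$, with $M_0=\emptyset$, each obtained from the previous one by handles of index at most $n-1$.

We construct admissible, conformally compact metrics $g_i$ on $\Int M_i$, and compact sets $K_i\subset\Int M_i$, by induction, starting from $K_0=\emptyset$. Given $g_i$, which is complete, choose $K_i$ to contain $M_{i-1}$ and the closed unit $g_i$-neighborhood of $K_{i-1}$. Then use Proposition~\ref{prop:handle} to find $g_{i+1}$ that agrees with $g_i$ on $K_i$.

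The sets $K_i$ exhaust $M$, so the $g_i$ stabilize to an admissible metric on $M$. A path from $K_{i-1}$ to the complement of $K_i$ has length at least $1$. Hence this metric is complete.
\end{proof}

\section{Applications}\label{sec:app}

We continue to assume~\eqref{eq:range}.

\subsection{Prescribed conformal infinity}

Wang and Zhu~\cite{WZ} construct negatively curved metrics with prescribed conformal infinity on a restricted class of compact manifolds. For $\Ric_k<0$ no restriction is needed.

\begin{corollary}
Let $W$ be a compact connected $n$-manifold with nonempty boundary, and let $h$ be a metric on $\partial W$. Then $\Int W$ has a complete metric with $\Ric_k<0$ that equals $dt^2+e^{2t}h$ outside a compact set.
\end{corollary}

\begin{proof}
The manifold $W$ has a handle decomposition without handles of index $n$. Apply Propositions~\ref{prop:caps} and~\ref{prop:handle}, and then Lemma~\ref{lem:ends}.
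\end{proof}

\subsection{Minimal submanifolds}

Negative Ricci curvature need not pass to minimal submanifolds. For the metrics of Theorem~\ref{th:main} it does, up to a codimension that grows linearly with $n$.

\begin{corollary}
Every $n$-manifold has a complete metric in which all immersed minimal submanifolds of dimension at least $k+1$ have negative Ricci curvature. In particular, the closed ones have finite isometry group.
\end{corollary}

\begin{proof}
Take a complete metric with $\Ric_k<0$. By averaging, $\Ric_{m-1}<0$ for all $k+1\leq m\leq n$. Let $\Sigma$ be minimal of dimension $m$, and let $v,e_1,\dots,e_{m-1}$ be an orthonormal basis of one of its tangent spaces. The Gauss equation gives
\[\Ric_\Sigma(v,v)=\sum_i\sec(v\wedge e_i)-|\mathrm{II}(v,v)|^2-\sum_i|\mathrm{II}(v,e_i)|^2<0.\]
The last claim is Bochner's theorem.
\end{proof}

\end{document}
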